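\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\title[Field theories and simply connected manifolds]{Field Theories Classify Simply Connected Manifolds Only Below Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study what topological field theories detect when no semisimplicity is assumed. We show that they classify closed simply connected topological $4$-manifolds and detect definite intersection forms in every dimension $4k$. Semisimple theories do neither. In dimension six we determine exactly which simply connected manifolds are distinguished by some field theory over some field. The answer is a congruence condition, together with a determinant condition that is present only when $b_3=0$. It follows that in every dimension $d\geq 6$ there are arbitrarily large families of simply connected manifolds, pairwise not homotopy equivalent, on which all field theories agree.

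Along the way, we construct field theories with non-computable partition functions in every dimension $d\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about topological field theories (TFTs) is which manifolds they can tell apart. Reutter and Schommer-Pries~\cite{RSP}, extending~\cite{Reu}, showed that \emph{semisimple} theories in even dimensions see at most the stable diffeomorphism class, and that they see all of it under a finiteness hypothesis. In this paper we study the question for simply connected manifolds, with no hypothesis on the theory and no finiteness hypothesis on the manifold.

All manifolds are oriented, and they are smooth unless called topological. A \emph{TFT} is a symmetric monoidal functor from the oriented bordism category to super vector spaces over an arbitrary field. Two closed manifolds are \emph{indistinguishable} if every TFT has the same value on both.

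Our first result shows that giving up semisimplicity is enough to recover Freedman's classification.

\begin{maintheorem}\label{thm:A}
Let $M$ be a closed simply connected topological $4$-manifold. There is a TFT on the topological bordism category with value $1$ on $M$, and value $0$ on every closed simply connected topological $4$-manifold that is not orientation-preservingly homeomorphic to $M$.
\end{maintheorem}

Kreck and Teichner~\cite{KT} proved that unitary TFTs classify simply connected $5$-manifolds, and raised the case of dimension six. Our main result settles that case for all TFTs. When $H_2$ is torsion-free, a \emph{local equivalence} between simply connected $6$-manifolds $M$ and $N$ is an isomorphism
\[
g\colon H_2(M)\otimes\widehat\ZZ\longrightarrow H_2(N)\otimes\widehat\ZZ
\]
that preserves the cubic form, $p_1$ and $w_2$. The general definition is Definition~\ref{def:local}. Integral bases give $g$ a determinant in $\widehat\ZZ^\times$, well defined up to sign.

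\begin{maintheorem}\label{thm:B}
Closed simply connected $6$-manifolds $M$ and $N$ are indistinguishable if and only if one of the following holds.
\begin{enumerate}
\item $b_3(M)=b_3(N)>0$, and there is a local equivalence from $M$ to $N$.
\item $b_3(M)=b_3(N)=0$, and there is a local equivalence from $M$ to $N$ of determinant $\pm1$.
\end{enumerate}
If neither holds, then $M$ and $N$ are distinguished by a TFT over $\CC$.
\end{maintheorem}

\subsection{Manifold results}
By \cite[Cor.~1.5]{RSP}, semisimple theories classify simply connected $6$-manifolds with finite $\pi_2$. Question~1.3 of that paper asks whether such finiteness assumptions can be weakened. Novey~\cite{Nov} found simply connected manifolds of different homotopy types in all dimensions $\geq6$ that are not distinguished by \emph{ordinary} TFTs, a class defined by a strong semisimplicity condition. For arbitrary TFTs, Gripaios and Randal-Williams~\cite{GRW} proved that homotopy $(4k-1)$-spheres bounding parallelizable manifolds are invisible. These results leave open whether non-semisimple theories detect at least the homotopy type of a simply connected manifold. They do not.

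\begin{theorem}\label{thm:fail}
In every dimension $d\geq6$ there are arbitrarily large finite families of closed simply connected $d$-manifolds that are pairwise indistinguishable and pairwise not homotopy equivalent.
\end{theorem}

Thus TFTs determine the homeomorphism types of closed simply connected $d$-manifolds exactly when $d\leq5$, where for $d=4$ we use the topological bordism category.

The two cases of Theorem~\ref{thm:B} really differ. Let $P_t$ be the simply connected spin $6$-manifold with $H^3=0$ and $H^2=\ZZ\xi$, where $\xi^3=t^3$ and $p_1\xi=4t$. Then
\[
\CP^3\#P_6\qquad\text{and}\qquad P_2\#P_3
\]
are distinguished by a TFT, but not by a semisimple one. After connected sum with $S^3\times S^3$ they are still not homotopy equivalent, and no TFT distinguishes them.

Theorem~\ref{thm:A} rests on the following result, which holds in both the smooth and the topological category.

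\begin{theorem}\label{thm:definite}
Let $M$ be a closed connected $4k$-manifold with $b_1(M)=0$ and definite intersection form. There is a TFT with value $1$ on $M$, and value $0$ on every closed connected manifold whose intersection form is not isometric to that of $M$.
\end{theorem}

Highly connected manifolds with different definite forms give the classical examples of stably diffeomorphic manifolds that are not homotopy equivalent~\cite{KS}. So the upper bound \cite[Thm.~A]{RSP} fails without semisimplicity, already for $(2k-1)$-connected $4k$-manifolds with $k\geq2$.

We do not obtain an exact answer above dimension six.

\begin{question}
What is the analogue of Theorem~\ref{thm:B} in dimensions $d\geq7$? By Theorem~\ref{thm:definite}, it cannot in general be a congruence condition.
\end{question}

\subsection{Field theories from invariants of finite rank}
An invariant $f$ of closed connected manifolds has \emph{finite rank} if, for each connected hypersurface $Y$, the matrix of values $f(W\cup_YW')$ has finite rank. Partition functions have this property. In Theorem~\ref{thm:realize} we prove a converse: an invariant of finite rank that vanishes whenever $b_1>0$ is a partition function. The proof combines the universal construction of~\cite{BHMV} with a Frobenius algebra whose handle operator is zero. Related rank conditions appear in~\cite{FLS} for graphs and in~\cite{KOK} for surfaces.

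Our construction uses super vector spaces in characteristic zero. In positive characteristic ordinary vector spaces suffice. In particular, the theories of Theorems~\ref{thm:A} and~\ref{thm:definite} can be chosen to take values in vector spaces over $\FF_2$.

The same construction shows that TFTs in dimensions above two cannot all be described by finite algebraic data.

\begin{theorem}\label{thm:wild}
For every $d\geq3$ there is an algorithmically constructible sequence of closed connected $d$-manifolds $M_r$ with the following property. For every field $k$ and every sequence $c_r\in k$, some TFT $Z$ over $k$ satisfies $Z(M_r)=c_r$ for all $r$.

In particular, there are continuum many TFTs over $\FF_2$, and some have non-computable partition functions.
\end{theorem}

The idea is borrowed from Courcelle's observation~\cite{Cou} that an arbitrary set of square grids is a recognizable set of graphs.

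\subsection{What is invisible to field theories}
The upper bound in Theorem~\ref{thm:B} also uses only finite rank. We place manifolds in families obtained by regluing along one fixed hypersurface. After reduction to a finite field, the partition function is periodic on such a family. This reduction is Mal'cev's argument, which was applied to TFTs in~\cite{GRW}. Congruences were used for torus bundles by Funar~\cite{Fun}.

Two families suffice. The first changes the bordism class that classifies the manifold. The second needs a summand $S^3\times S^3$ and changes the determinant. When there is no such summand, we detect the determinant by the torsion of a truncated chain complex. The use of torsion in field theory goes back at least to~\cite{FN}.

\subsection{Organization of the paper}
Section~\ref{sec:rank} develops invariants of finite rank. Section~\ref{sec:forms} proves Theorems~\ref{thm:definite} and~\ref{thm:A}. Section~\ref{sec:upper} proves that the conditions of Theorem~\ref{thm:B} imply indistinguishability, and Section~\ref{sec:lower} proves the converse. Section~\ref{sec:examples} contains the examples and the proofs of Theorems~\ref{thm:fail} and~\ref{thm:wild}.

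\section{Finite rank and topological field theories}\label{sec:rank}

\subsection{The realization theorem}
Fix $d\geq3$ and a field $k$. An \emph{invariant} is a $k$-valued function on the oriented diffeomorphism classes of closed connected $d$-manifolds. Let $Y$ be a closed connected $(d-1)$-manifold. A \emph{filling} of $Y$ is a connected bordism $\emptyset\to Y$, and a \emph{cofilling} is a connected bordism $Y\to\emptyset$. Every statement about fillings below has a mirror statement about cofillings.

\begin{definition}
An invariant $f$ has \emph{finite rank} if for every $Y$ the matrix $f(W\cup_YW')$, indexed by fillings $W$ and cofillings $W'$, has finite rank.
\end{definition}

The partition function of a TFT $Z$ has finite rank, because $Z(Y)$ is finite-dimensional. Sums and products of invariants of finite rank have finite rank. A matrix with finitely many distinct rows, or finitely many distinct columns, has finite rank over any field.

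For $f$ of finite rank, let $U(Y)$ be the vector space spanned by the fillings of $Y$, modulo the combinations that pair to zero with every cofilling. It is finite-dimensional, and the cofillings span its dual.

\begin{theorem}\label{thm:realize}
Let $f$ be an invariant of finite rank with $f(M)=0$ whenever $b_1(M)>0$. Then there is a TFT $Z$ over $k$ with $Z(M)=f(M)$ for all closed connected $M$. If $k$ has positive characteristic, $Z$ can be chosen to take values in ordinary vector spaces. The same holds in the topological category.
\end{theorem}

\begin{proof}
Let $W$ be a connected bordism with incoming components $Y_1,\dots,Y_m$ and outgoing components $Y'_1,\dots,Y'_n$. Define
\[
U(W)\colon\bigotimes_iU(Y_i)\longrightarrow\bigotimes_jU(Y'_j)
\]
by its matrix coefficients: cap the boundary components with fillings and cofillings, and apply $f$. This is well defined, since capping all components but one produces a filling or cofilling of the remaining one. Cylinders go to identities. The maps $U(W)$ have two further properties.
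\begin{enumerate}
\item[(a)] If two connected bordisms are glued along exactly one component $Y$, then $U$ of the result is the contraction of the two tensors along $U(Y)$. After capping all other components, this is the definition of the pairing on $U(Y)$.
\item[(b)] If the interior of $W$ contains a closed connected oriented non-separating hypersurface, then $U(W)=0$. Indeed, every capping of $W$ has $b_1>0$.
\end{enumerate}

Let $A$ be the exterior algebra on odd generators $\theta_1,\theta_2$, with the even Frobenius form $\varepsilon(1)=\varepsilon(\theta_1\theta_2)=1$. In characteristic $p$ we may instead take $A=k[x]/(x^p)$, with any form satisfying $\varepsilon(1)=\varepsilon(x^{p-1})=1$. The handle element $h\in A$ is characterized by the property that $\varepsilon(ha)$ is the supertrace of multiplication by $a$. This supertrace vanishes for $a=1$ and for nilpotent $a$, so $h=0$. Hence the two-dimensional TFT of $A$ vanishes on all connected surfaces of positive genus. Let $E_{m,n}\colon A^{\otimes m}\to A^{\otimes n}$ be its value on the connected surface of genus zero.

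For connected $Y$ and $W$ put
\[
Z(Y)=U(Y)\otimes A,\qquad Z(W)=U(W)\otimes E_{m,n},
\]
with $U(Y)$ in even degree. Extend to disjoint unions by tensor products. This assignment respects identities, disjoint unions and symmetries.

It remains to check composition, and we may assume that the composite bordism is connected. Form the graph whose vertices are the components of the two bordisms and whose edges are the components of the gluing hypersurface. If the graph is a tree, then the $U$-factors compose correctly by (a), and the surfaces glue to a surface of genus zero. If it is not a tree, then $Z$ of the composite is zero by (b). The composite of the linear maps is then zero too, because the surfaces glue to one of positive genus.

Finally, $Z(M)=f(M)\varepsilon(1)=f(M)$ for closed connected $M$. Nothing in the argument uses smoothness.
\end{proof}

\subsection{Two sources of finite rank}
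Let $X\to BSO(d)$ have $\pi$-finite fibers. Write $X(M)$ for the $\pi$-finite space of $X$-structures on a compact manifold $M$. Write $\int_{X(M)}$ for the sum over its components, weighted by homotopy cardinality \cite[Def.~2.1]{RSP}. Finite rank makes sense for invariants of $X$-manifolds: one fixes an $X$-structure on $Y$ and uses fillings and cofillings with structures extending it.

\begin{lemma}\label{lem:integral}
Let $s$ be a complex-valued invariant of $X$-manifolds of finite rank. Then $M\mapsto\int_{a\in X(M)}s(M,a)$ has finite rank.
\end{lemma}

\begin{proof}
The space $X(W\cup_YW')$ is the homotopy pullback of $X(W)$ and $X(W')$ over $X(Y)$. By the Fubini theorem \cite[Prop.~2.2]{RSP}, the integral equals
\[
\int_{b\in X(Y)}\int_{a\in X(W)_b}\int_{a'\in X(W')_b}s(W\cup W',a\cup a'),
\]
where the subscripts denote homotopy fibers. For each of the finitely many components of $X(Y)$, the integrand is a finite sum of products $u_i(W,a)v_i(W',a')$. Integrate the two factors separately.
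\end{proof}

The second source is cohomology with finite coefficients. For $M=W\cup_YW'$, the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:MV}
\dim H^*(W;\FF_p)\leq\dim H^*(M;\FF_p)+\dim H^*(Y;\FF_p).
\end{equation}

\begin{lemma}\label{lem:ring}
Fix $Y$, a prime $p$ and a bound $\beta$. The fillings $W$ with $\dim H^*(W;\FF_p)\leq\beta$ fall into finitely many \emph{cohomological types} with the following property. For every cofilling $W'$, the graded ring $H^*(W\cup_YW';\FF_p)$ depends, up to isomorphism, only on $W'$ and the type of $W$.
\end{lemma}

\begin{proof}
Up to homotopy equivalence, we may take $Y$ to be a fixed finite ordered simplicial complex, and $W,W'$ to be ordered complexes containing it. This also covers topological manifolds. Put $H=H^*(W;\FF_p)$. Choose linear maps $s\colon H\to C^*(W)$ and $h\colon H\otimes H\to C^{*-1}(W)$ such that $s$ selects representing cocycles and
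\[
s(a)s(b)-s(ab)=\delta h(a,b).
\]
The type of $W$ is the isomorphism class of the ring $H$ together with the restrictions of $s$ and $h$ to $C^*(Y)$. There are finitely many types.

Since $C^*(W')\to C^*(Y)$ is onto, the cohomology of $W\cup W'$ is computed by the complex of pairs $(a,c)\in H\oplus C^*(W')$ with $s(a)|_Y=c|_Y$. The product of cocycles $(a,c)$ and $(b,c')$ is represented by $(ab,\,cc'-\delta e)$, where $e$ is the extension by zero of $h(a,b)|_Y$ to $W'$. Both descriptions involve only $W'$ and the type of $W$.
\end{proof}

\subsection{Periodicity}
A \emph{twist family} consists of a filling $W$ and a cofilling $W'$ of some $Y$, together with orientation-preserving diffeomorphisms $\varphi_1,\dots,\varphi_s$ of $Y$. Its members are the manifolds
\[
M_v=W\cup_{\varphi_1^{v_1}\cdots\varphi_s^{v_s}}W',\qquad v\in\ZZ^s.
\]

\begin{lemma}\label{lem:periodic}
Let $f$ have finite rank, and suppose $f(M)\neq f(N)$. Fix finitely many twist families. Then there are a subring $\mathcal O\subseteq k$ containing $f(M)$, $f(N)$ and all $f(M_v)$, a homomorphism $\pi$ from $\mathcal O$ to a finite field, and an even integer $n>0$, such that:
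\begin{enumerate}
\item $\pi f(M)\neq\pi f(N)$;
\item in each family, $\pi f(M_v)$ depends only on $v$ modulo $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\varphi_i$ acts invertibly on $U(Y)$, and $f(M_v)$ is a matrix coefficient of $\varphi_1^{v_1}\cdots\varphi_s^{v_s}$. Choose a basis of $U(Y)$ for each family. Let $\mathcal O$ be generated by the entries of the $\varphi_i^{\pm1}$, the coordinates of the fillings and cofillings, and the elements $f(M)$, $f(N)$ and $(f(M)-f(N))^{-1}$. This is a finitely generated ring, so its quotient by a maximal ideal is a finite field. Let $\pi$ be such a quotient map, and let $n$ be an even common multiple of the orders of the reduced matrices.
\end{proof}

\section{Intersection forms and topological four-manifolds}\label{sec:forms}

In this section $d=2q$ with $q$ even, and manifolds may be smooth or topological. For a compact $d$-manifold $W$, let $\Lambda(W)$ be $H_q(W;\ZZ)$ modulo the radical of the intersection form.

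\subsection{Splitting a definite form}
Fix $Y$, and let $T$ be the torsion subgroup of $H_{q-1}(Y)$. For a filling $W$, put
\[
T_W=\ker\bigl(T\to H_{q-1}(W)\bigr).
\]
Given $y\in T_W$, choose $u\in H_q(W,Y)$ with boundary $y$. A non-zero multiple of $u$ comes from $H_q(W)$, so intersection with $u$ vanishes on the radical. It therefore defines an element of the dual lattice $\Lambda(W)^*$. Another choice of $u$ changes this element by a vector of $\Lambda(W)$. We obtain a homomorphism
\[
\gamma_W\colon T_W\longrightarrow\Lambda(W)^*/\Lambda(W).
\]

\begin{lemma}\label{lem:glue}
Suppose that $M=W\cup_YW'$ has positive definite intersection form. Then $\Lambda(W)\oplus\Lambda(W')$ is a sublattice of $\Lambda(M)$ of index at most $|T|$. Moreover, $\Lambda(M)$ is the preimage in $\Lambda(W)^*\oplus\Lambda(W')^*$ of
\[
\{(\gamma_W(y),-\gamma_{W'}(y)) : y\in T_W\cap T_{W'}\}.
\]
\end{lemma}

\begin{proof}
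The map $H_q(W)\to\Lambda(M)$ preserves the forms. Its target is definite, so its kernel is exactly the radical. Hence $\Lambda(W)$ and $\Lambda(W')$ are orthogonal positive definite sublattices of $\Lambda(M)$. By Novikov additivity of the signature, their ranks add up to $\rk\Lambda(M)$.

It follows that $H_q(W)\oplus H_q(W')\to H_q(M)$ has finite cokernel. The Mayer--Vietoris boundary identifies this cokernel with the kernel of $H_{q-1}(Y)\to H_{q-1}(W)\oplus H_{q-1}(W')$. Being finite, that kernel equals $T_W\cap T_{W'}$. This bounds the index.

A class in $H_q(M)$ with Mayer--Vietoris boundary $y$ restricts to relative classes on $W$ and $W'$ with boundaries $y$ and $-y$. These relative classes compute its intersections with $\Lambda(W)$ and $\Lambda(W')$, which gives the last assertion.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:definite} and~\ref{thm:A}}

\begin{proof}[Proof of Theorem~\ref{thm:definite}]
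Reversing all orientations if necessary, assume that $\Lambda(M)$ is positive definite, of rank $r$. Choose a prime $p$ such that $H_*(M)$ has no $p$-torsion. Put $f(P)=1$ if
\[
H^*(P;\FF_p)\cong H^*(M;\FF_p)\text{ as graded rings}\quad\text{and}\quad\Lambda(P)\cong\Lambda(M),
\]
and $f(P)=0$ otherwise. Since $H^1(M;\FF_p)=0$, the invariant $f$ vanishes when $b_1>0$. By Theorem~\ref{thm:realize}, it suffices to show that $f$ has finite rank.

Fix $Y$, and discard the zero rows and columns of the matrix $f(W\cup_YW')$. Let $W$ be a remaining filling. Its $\FF_p$-cohomology has bounded dimension by~\eqref{eq:MV}. By Lemma~\ref{lem:glue} and unimodularity of $\Lambda(M)$, the lattice $\Lambda(W)$ is positive definite, of rank at most $r$ and discriminant at most $|T|^2$. There are only finitely many such lattices~\cite{MH}. Hence there are finitely many possibilities for the cohomological type of $W$ together with the isomorphism class of $(\Lambda(W),T_W\subseteq T,\gamma_W)$.

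We claim that these data for $W$ and $W'$ determine $f(P)$, where $P=W\cup W'$. By Lemma~\ref{lem:ring}, they determine whether the condition on cohomology rings holds. Suppose that it does. Then $\rk\Lambda(P)\leq r$, and the signature of $P$ is $\rk\Lambda(W)+\rk\Lambda(W')$. If this signature is not $r$, then $f(P)=0$. If it is $r$, then $\Lambda(P)$ is positive definite, and Lemma~\ref{lem:glue} computes it from the data. So the matrix has finitely many distinct rows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $f(P)=1$ if $P$ has the same $\FF_2$-cohomology ring, signature and Kirby--Siebenmann invariant as $M$, and $f(P)=0$ otherwise. The last two invariants are additive under gluing along a $3$-manifold. For fixed $Y$, a filling with non-zero row has bounded cohomology by~\eqref{eq:MV}, and hence bounded signature. Lemma~\ref{lem:ring} shows that there are finitely many distinct rows. So $f$ is a partition function by Theorem~\ref{thm:realize}. If $M$ is definite, take the tensor product of this theory with that of Theorem~\ref{thm:definite}.

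Suppose the resulting theory is non-zero on a simply connected manifold $N$. Then $\Lambda(N)$ and $\Lambda(M)$ have the same rank, parity and signature. If they are indefinite, they are therefore isometric~\cite{MH}. If they are definite, they are isometric by construction. By Freedman's theorem~\cite{FQ}, the intersection form and the Kirby--Siebenmann invariant determine the oriented homeomorphism type.
\end{proof}

\section{Six-manifolds and congruences}\label{sec:upper}

\subsection{The classification of simply connected six-manifolds}
Let $G$ be a finitely generated abelian group with a homomorphism $w\colon G\to\ZZ/2$. Let $B(G,w)$ be the homotopy pullback of
\[
BSO\xrightarrow{\ w_2\ }K(\ZZ/2,2)\xleftarrow{\ w\ }K(G,2).
\]
We write $\Omega(G)$ for the bordism group of $6$-manifolds with a $B(G,w)$-structure, leaving $w$ implicit. It is finitely generated, and finite if $G$ is finite. It is functorial for homomorphisms that preserve $w$.

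Up to homotopy, a $B(G,w)$-structure on a simply connected manifold $M$ is the same as a homomorphism $h\colon H_2(M)\to G$ with $wh=w_2(M)$. So a closed simply connected $6$-manifold has a canonical class $[M]\in\Omega(H_2M)$. If $h$ is an isomorphism, we call $(M,h)$ a \emph{marked} manifold of class $h_*[M]$.

\begin{theorem}[Wall, Jupp, Zhubr~\cite{Wal,Jup,Zhu}; see also {\cite[Thm.~D]{Kre}}]\label{thm:class}\leavevmode
\begin{enumerate}
\item Every element of $\Omega(G)$ is the class of a marked manifold with $b_3=0$.
\item Marked manifolds with the same class and the same $b_3$ are orientation-preservingly diffeomorphic.
\item If $G$ is free, an element of $\Omega(G)$ is determined by the trilinear cup product form and the linear form $p_1$ that it defines on $\Hom(G,\ZZ)$.
\end{enumerate}
\end{theorem}

In particular, a closed simply connected $6$-manifold with $b_3>0$ has a summand $S^3\times S^3$. For even $m$, the map $w$ descends to $G/m$.

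\begin{definition}\label{def:local}
Let $M,N$ be closed simply connected $6$-manifolds, with $G=H_2(M)$ and $G'=H_2(N)$. A \emph{local equivalence} is an isomorphism $g\colon G\otimes\widehat\ZZ\to G'\otimes\widehat\ZZ$ that preserves $w_2$ and, for every even $m$, carries the image of $[M]$ in $\Omega(G/m)$ to the image of $[N]$ in $\Omega(G'/m)$. Its \emph{determinant} is that of the induced map modulo torsion, computed in integral bases.
\end{definition}

\begin{lemma}\label{lem:free}
If $G$ and $G'$ are free, an isomorphism $g$ preserving $w_2$ is a local equivalence if and only if it preserves the cup product form and $p_1$ over $\widehat\ZZ$.
\end{lemma}

\begin{proof}
The reductions of the two forms modulo $m$ are characteristic numbers on $\Omega(G'/m)$. This gives one direction. For the other, fix $m$, and choose a homomorphism $\gamma\colon G\to G'$ congruent to $g$ modulo a multiple $m'$ of $m$. The forms of $\gamma_*[M]-[N]$ vanish modulo $m'$. By Theorem~\ref{thm:class}(3), the forms embed $\Omega(G')$ in a free abelian group of finite rank. So if $m'$ is sufficiently divisible, then $\gamma_*[M]-[N]$ is divisible by the order of $\Omega(G'/m)$, and it maps to zero there.
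\end{proof}

\begin{lemma}\label{lem:complete}
For every $n\geq1$, the kernel of $\Omega(G)\to\Omega(G/m)$ lies in $n\Omega(G)$ for all sufficiently divisible $m$.
\end{lemma}

\begin{proof}
For every finite abelian group $C$, the map
\[
H_*(K(G,2);C)\longrightarrow\varprojlim_m H_*(K(G/m,2);C)
\]
is an isomorphism. To see this, use the Serre spectral sequences of the maps $K(G,2)\to K(G/m,2)$. Their fibers $K(mG,2)$ are eventually products of copies of $\CP^\infty$, and sufficiently deep transition maps vanish on reduced homology with coefficients in $C$.

Now consider bordism with $\ZZ/n$ coefficients. It is computed by the James spectral sequence~\cite{Tei}, with $E^2$-term $H_i(K(G,2);\Omega^{\mathrm{Spin}}_j(\mathrm{pt};\ZZ/n))$. All these groups are finite, and inverse limits of finite groups are exact. Hence $\Omega(G;\ZZ/n)\cong\varprojlim\Omega(G/m;\ZZ/n)$. The finite subgroup $\Omega(G)/n$ therefore injects at some finite stage.
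\end{proof}

\subsection{Two twist families}
We use the following standard facts. Classes $u_1,\dots,u_b\in H_2$ of a simply connected $6$-manifold are represented by an embedded wedge of $2$-spheres. Its regular neighborhood $V$ is a boundary connected sum of $D^4$-bundles over $S^2$, determined by the values $w_2(u_i)$. Suppose that the ambient manifold is compact with simply connected boundary, and that the inclusion of $V$ is a homotopy equivalence. Then the complement of $V$ is a collar, by the $h$-cobordism theorem. In particular, every automorphism of $H_2(\natural^bS^2\times D^4)$ is induced by an orientation-preserving diffeomorphism.

\begin{proposition}\label{prop:twist}
Let $N$ be a closed simply connected $6$-manifold with $H_2(N)=G'$. There are elements $y_1,\dots,y_s$ generating a subgroup of finite index in $\Omega(G')$, and a twist family $N_v$ with $N_0=N$, such that $N_v$ is a marked manifold of class $[N]+\sum v_iy_i$ with $b_3(N_v)=b_3(N)$.
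\end{proposition}

\begin{proof}
Choose a free complement $F$ to the torsion subgroup of $G'$. Let $V\subset N$ be the neighborhood of a wedge of spheres representing a basis of $F$. Then $Y=\partial V$ is simply connected with $H_2(Y)=F$. Let $\varphi$ be an orientation-preserving diffeomorphism of $Y$ that acts trivially on $F$, and let $V_\varphi$ be the filling $V$ reparametrized by $\varphi$. Put
\[
c(\varphi)=[V_\varphi\cup_Y-V]\in\Omega(F),\qquad N_\varphi=V_\varphi\cup_Y(N\setminus\operatorname{int}V).
\]
The manifold $N_\varphi$ is simply connected, and $H_2(N_\varphi)\cong H_2(N\setminus\operatorname{int}V)\cong G'$. Its Euler characteristic equals that of $N$, and hence so does its third Betti number.

For three structured fillings of the same structured manifold, we have the bordism relation
\[
[W_1\cup-W_2]+[W_2\cup-W_3]=[W_1\cup-W_3].
\]
It shows that $c$ is a homomorphism, and that $[N_\varphi]-[N]$ is the image of $c(\varphi)$ in $\Omega(G')$.

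We claim that $c$ is onto. Represent a given element of $\Omega(F)$ by a marked manifold $P$ with $b_3=0$, and embed $V$ in $P$ compatibly with the marking. The complement is simply connected. By duality, its reduced homology is $F$, concentrated in degree two. So the complement is a second copy of $V$, again compatibly with the marking. Thus $P=V_\varphi\cup-V$ for some $\varphi$ acting trivially on $F$.

Choose $\varphi_i$ such that the $c(\varphi_i)$ generate $\Omega(F)$, and let $y_i$ be their images in $\Omega(G')$. These generate a subgroup of finite index, because $K(F,2)\to K(G',2)$ is a rational equivalence.
\end{proof}

For the second family, suppose that $G=\ZZ u\oplus G_0$. Let $\delta_t\colon G\to G$ multiply $u$ by $t$ and fix $G_0$. It preserves $w$ when $t$ is odd.

\begin{proposition}\label{prop:scale}
Let $M$ be a closed simply connected $6$-manifold with $b_3(M)>0$ and $H_2(M)=\ZZ u\oplus G_0$. There is a twist family $M_v$ with the following property. For every even $n>0$ and every $t$ coprime to $n$, there are $v\equiv v'\pmod n$ such that $M_v\cong M$, while $M_{v'}$ is a marked manifold of class $\delta_{t*}[M]$ with $b_3(M_{v'})=b_3(M)$.
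\end{proposition}

\begin{proof}
Write $M=M'\#(S^3\times S^3)$, and put $X=M'\#(S^2\times S^4)$. Let $z$ generate the new summand of $H_2(X)$. The class $w_2$ vanishes on the subgroup $L$ spanned by $z$ and $2u$. For $a_1,a_2\in L$, let $X(a_1,a_2)$ be the result of surgery on disjoint $2$-spheres representing $a_1$ and $a_2$. Such spheres are unique up to isotopy, and their framings are unique because $\pi_2SO(4)=0$.

The manifold $X(a_1,a_2)$ is simply connected, with second homology $H_2(X)/\langle a_1,a_2\rangle$. Its Euler characteristic is independent of $a_1$ and $a_2$, and $X(z,0)=M$. Handle slides in the trace of the surgery show that its diffeomorphism type is unchanged when $SL_2(\ZZ)$ acts on the pair $(a_1,a_2)$.

These manifolds form a twist family indexed by $L^2\cong\ZZ^4$. To see this, embed $V=\natural^4S^2\times D^4$ in $X$ so that its basis $e_1,e_2,e_3,e_4$ maps to $0,0,z,2u$. Let $W$ be the result of surgery on $V$ along $e_1$ and $e_2$. For $i\in\{1,2\}$ and $j\in\{3,4\}$, choose a diffeomorphism of $V$ that sends $e_i$ to $e_i+e_j$ and fixes the other basis vectors. Gluing $W$ to $X\setminus\operatorname{int}V$ by powers of these four diffeomorphisms gives the manifolds $X(a_1,a_2)$.

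Since $\gcd(t,n)=1$, the pairs $(z,0)$ and $(tz,nz)$ lie in the same $SL_2(\ZZ)$-orbit. So $X(tz,nz)\cong M$. The pair $(tz,nz)$ is congruent modulo $nL^2$ to $(tz+2nu,0)$. Since $\gcd(t,2n)=1$, the homomorphism
\[
H_2(X)\longrightarrow G,\qquad u\mapsto tu,\quad z\mapsto-2nu,\quad\text{the identity on }G_0,
\]
is onto, with kernel generated by $tz+2nu$. It therefore marks $X(tz+2nu,0)$. The trace of the surgery is a bordism from this marked manifold to $X$. The summand $S^2\times S^4$ bounds over $B(G,w)$, so the class is $\delta_{t*}[M']=\delta_{t*}[M]$.
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{thm:upper}
If $M$ and $N$ satisfy condition (1) or (2) of Theorem~\ref{thm:B}, then $f(M)=f(N)$ for every invariant $f$ of finite rank, over any field.
\end{theorem}

\begin{proof}
Suppose that $f(M)\neq f(N)$, and let $g$ be the given local equivalence. Choose splittings $G=T\oplus F$ and $G'=T'\oplus F'$ into torsion and free parts, with bases of $F$ and $F'$. If $\det g\neq\pm1$, then $b_3(M)>0$ and $F\neq0$. In that case let $u$ be the first basis vector of $F$.

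Apply Lemma~\ref{lem:periodic} to the family of Proposition~\ref{prop:twist} and, if $\det g\neq\pm1$, also to the family of Proposition~\ref{prop:scale}. We obtain $\pi$ and $n$. By Lemma~\ref{lem:complete}, there is a multiple $m$ of $n|T|$ such that
\begin{equation}\label{eq:kernel}
\ker\bigl(\Omega(G')\to\Omega(G'/m)\bigr)\subseteq\langle ny_1,\dots,ny_s\rangle.
\end{equation}

If $\det g=\pm1$, put $M_1=M$ and $\delta=\mathrm{id}$. Otherwise choose $t\equiv\det g\pmod m$, put $\delta=\delta_t$, and let $M_1$ be the manifold $M_{v'}$ of Proposition~\ref{prop:scale}. In both cases $M_1$ is marked by $G$, has class $\delta_*[M]$, and satisfies
\[
b_3(M_1)=b_3(N),\qquad \pi f(M_1)=\pi f(M).
\]

Modulo $m$, the map $g\delta^{-1}$ is block triangular. It restricts to an isomorphism $T\to T'$, and its block $F/m\to F'/m$ has determinant $\pm1$. Since $SL_b(\ZZ)\to SL_b(\ZZ/m)$ is onto, it lifts to an isomorphism $\gamma\colon G\to G'$. This preserves $w_2$ because $m$ is even.

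Change the marking of $M_1$ by $\gamma$. Its class becomes $(\gamma\delta)_*[M]$, which agrees with $[N]$ in $\Omega(G'/m)$. By~\eqref{eq:kernel} and Theorem~\ref{thm:class}(2), we have $M_1\cong N_v$ for some $v\equiv0\pmod n$. Therefore $\pi f(M)=\pi f(M_1)=\pi f(N)$, a contradiction.
\end{proof}

\section{Torsion and the main theorem}\label{sec:lower}

Throughout this section, $M$ and $N$ are closed simply connected $6$-manifolds on which all TFTs over $\CC$ agree. We put $G=H_2(M)$ and $G'=H_2(N)$.

\subsection{Finite path integrals detect local equivalence}
Let $A$ be a finite abelian group with a homomorphism $w\colon A\to\ZZ/2$. Let $X$ be the pullback of $B(A,w)$ to $BSO(6)$, and let $\omega$ be a character of $\Omega(A)$. By \cite[\S4.1]{RSP}, there is a TFT with partition function $P\mapsto\int_{X(P)}\omega$. If $P$ is simply connected, each component of $X(P)$ has homotopy cardinality $|A|/2$. The value of the theory is then
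\begin{equation}\label{eq:FP}
\frac{|A|}{2}\sum_{h}\omega(h_*[P]),
\end{equation}
where $h$ ranges over the homomorphisms $H_2(P)\to A$ with $wh=w_2(P)$.

\begin{proposition}\label{prop:genus}
There is a local equivalence from $M$ to $N$, and $b_3(M)=b_3(N)$.
\end{proposition}

\begin{proof}
We use the Lov\'asz-type counting argument of~\cite{RSP}. Apply~\eqref{eq:FP} to every subgroup of $A$, with the restricted $w$ and the pulled back $\omega$. M\"obius inversion shows that the sums over \emph{surjective} $h$ agree for $M$ and $N$. As $\omega$ is arbitrary, the multisets of classes $h_*[M]$ and $h_*[N]$, with $h$ surjective, coincide.

Take $A=G'/m$ with $m$ even. We obtain a surjection $G/m\to G'/m$ that preserves $w_2$ and carries the class of $M$ to that of $N$. By symmetry the two groups have the same order, so it is an isomorphism. Such isomorphisms form an inverse system of non-empty finite sets, and any element of the limit is a local equivalence.

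In particular $b_2(M)=b_2(N)$. The invertible theory with partition function $2^\chi$ gives $\chi(M)=\chi(N)$, and hence $b_3(M)=b_3(N)$.
\end{proof}

\subsection{Truncated torsion has finite rank}
Assume from now on that $b_3(M)=0$. Let $T$ be the torsion subgroup of $G$. Fix an even multiple $m$ of $|T|$, and put
\[
\ell=m|T|,\qquad R=\ZZ/\ell,\qquad A=G/\ell.
\]
Let $a_M\in H^2(M;A)$ correspond to the projection $G\to A$.

Call a closed connected $6$-manifold $P$ \emph{admissible} if $H_i(P;R)\cong H_i(M;R)$ for all $i$. We have $H_1(M;R)=0$, and $H_3(M;R)\cong T\oplus T$ has no element of order $\ell$. Hence an admissible manifold satisfies $b_1=b_3=0$.

For a finite simplicial complex $K$, let $\tau K$ be the complex of free abelian groups
\[
B_2(K)\longrightarrow C_2(K)\longrightarrow C_1(K)\longrightarrow\widetilde C_0(K)
\]
in degrees $3,2,1,0$. Here $B_2$ denotes the boundaries and $\widetilde C_0$ the kernel of the augmentation. This complex computes the reduced homology of $K$ in degrees $\leq2$, and it computes $H^2(K;A)$.

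A chain homotopy equivalence $\tau K\otimes R\to\tau K'\otimes R$ has a Whitehead torsion in $R^\times/\{\pm1\}$, computed in any integral bases. We call it \emph{simple} if this torsion is trivial. Equivalences defined over $\ZZ$ are simple, so the notion does not depend on triangulations.

For $a\in H^2(P;A)$, put $s(P,a)=1$ if $P$ is admissible and there is a simple equivalence
\[
\theta\colon\tau P\otimes R\longrightarrow\tau M\otimes R\qquad\text{with}\qquad\theta^*a_M=a.
\]
Put $s(P,a)=0$ otherwise. An $X$-structure determines a class in $H^2(P;A)$, so $s$ is an invariant of $X$-manifolds.

\begin{lemma}\label{lem:reduce}
Let $D\subseteq E$ be complexes in degrees $0,\dots,6$, such that $D$ and $E/D$ consist of finitely generated free $R$-modules. Suppose that $\dim H_*((E/D)\otimes\FF_p)\leq\beta$ for every prime $p\mid\ell$. Then $E=E_1\oplus Q$, where both summands are complexes of free modules, $Q$ is contractible, $D\subseteq E_1$, and the rank of $E_1/D$ is bounded in terms of $\beta$.
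\end{lemma}

\begin{proof}
Over each local factor of $R$, the complex $E/D$ is the sum of a minimal complex of rank at most $\beta$ and of elementary contractible complexes. Comparing ranks degree by degree, the numbers of elementary summands in a given pair of degrees differ by at most $2\beta$ between any two primes. Split off the smallest of these numbers at all primes simultaneously. This gives a free contractible summand $Q$ of $E/D$ with free complement of bounded rank. Lift $Q$ to $E$ by lifting the top generator of each elementary summand, and let $E_1$ be the preimage of the complement.
\end{proof}

\begin{proposition}\label{prop:torsion}
The invariant $s$ of $X$-manifolds has finite rank.
\end{proposition}

\begin{proof}
Fix $Y$ with a triangulation and an $X$-structure. Represent its map to $K(A,2)$ by a cocycle $b$. A structured filling $W$ can be triangulated relative to $Y$, and then carries a cocycle $a$ extending $b$. We discard the fillings and cofillings that occur in no admissible manifold. The remaining ones have bounded $\FF_p$-homology for all $p\mid\ell$, by~\eqref{eq:MV}.

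First apply Lemma~\ref{lem:reduce} to $C_*(Y;R)\subseteq C_*(W;R)$. There are finitely many possibilities for the resulting small complex containing $C_*(Y;R)$. The small complexes of $W$ and $W'$ determine $H_*(W\cup W';R)$, and so they determine whether $W\cup W'$ is admissible.

Next, for a subgroup $K$ of the torsion of $H_2(Y)$, let $\tau_KY$ be the complex obtained from $\tau Y$ by replacing $B_2(Y)$ with the group of cycles whose class lies in $K$. Let $K_W$ be the group of torsion classes in $H_2(Y)$ that die in $H_2(W)$. Then $\tau_{K_W}Y$ is a subcomplex of $\tau W$. It is a direct summand in each degree. In degree three this holds because it is the intersection of $B_2(W)$ with the saturation of $B_2(Y)$ in $C_2(W)$.

The homology of $\tau W\otimes\FF_p$ is a quotient of the reduced $\FF_p$-homology of $W$. So Lemma~\ref{lem:reduce} applies to $D=\tau_{K_W}Y\otimes R$ and $E=\tau W\otimes R$. Choose a basis of the resulting complex $E_1$, and record the following data:
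\begin{itemize}
\item the subgroup $K_W$;
\item the based complex $E_1$, with the inclusion $D\to E_1$;
\item the restriction of the cocycle $a$ to $E_1$;
\item the torsion $u_W\in R^\times/\{\pm1\}$ of the inclusion $E_1\to E$.
\end{itemize}
There are finitely many possibilities for these data.

Suppose that $P=W\cup W'$ is admissible. Then $H_3(P)$ is finite. So the kernel of $H_2(Y)\to H_2(W)\oplus H_2(W')$ is finite, and it equals $K=K_W\cap K_{W'}$. Consequently
\[
0\longrightarrow\tau_KY\longrightarrow\tau W\oplus\tau W'\longrightarrow\tau P\longrightarrow0
\]
is exact. Thus $\tau P\otimes R$ is simply equivalent to the mapping cone of $\tau_KY\otimes R\to E\oplus E'$. This map factors through $E_1\oplus E_1'$. The cone of $\tau_KY\otimes R\to E_1\oplus E_1'$ includes into the larger cone as an equivalence with torsion $u_Wu_{W'}$. On the smaller cone, the glued cohomology class is represented by the restrictions of $a$ and $a'$.

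Hence the recorded data determine $s(P,a\cup a')$, and the matrix of $s$ has finitely many distinct rows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
By Theorem~\ref{thm:upper} and Proposition~\ref{prop:genus}, it remains to find a local equivalence of determinant $\pm1$ when $b_3=0$. We already know that $G'\cong G$ as groups.

A character $\omega$ of $\Omega(A)$ is an invariant of $X$-manifolds of rank at most one. By Proposition~\ref{prop:torsion} and Lemma~\ref{lem:integral}, the invariant $P\mapsto\int_{X(P)}s\,\omega$ has finite rank. It vanishes when $b_1>0$, so it is a partition function by Theorem~\ref{thm:realize}. It therefore agrees on $M$ and $N$, for every $\omega$. Since $s(M,a_M)=1$, there is a homomorphism $h\colon G'\to A$, preserving $w_2$, with
\[
s(N,h)=1\qquad\text{and}\qquad h_*[N]=(a_M)_*[M].
\]

Over $\ZZ$, both $\tau M$ and $\tau N$ are equivalent to the same complex
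\[
C\colon\quad\ZZ^j\xrightarrow{\ (\Delta,\,0)\ }\ZZ^j\oplus\ZZ^b
\]
in degrees three and two. Here $\Delta$ is diagonal, with prime power entries and cokernel $T$. So $h$ is induced on $H_2$ by a simple self-equivalence $\theta$ of $C\otimes R$.

Fix a prime $p\mid m$, and write $m_p$ and $\ell_p$ for the $p$-parts of $m$ and $\ell$. Over $\ZZ/\ell_p$, the summands of $C$ belonging to other primes are contractible. Removing them does not change the torsion of a self-equivalence. The remaining complex is minimal, so $\theta$ acts on it by isomorphisms $\theta_3$ and
\[
\theta_2=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix},\qquad\text{with}\qquad\alpha\Delta=\Delta\theta_3,\quad\gamma\Delta=0.
\]
Now $\det\Delta=\ell_p/m_p$. It follows that $\gamma\equiv0$ and $\det\alpha\equiv\det\theta_3$ modulo $m_p$. The torsion $\det\theta_2/\det\theta_3$ is therefore congruent to $\det\delta$ modulo $m_p$.

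The torsion of $\theta$ is $\pm1$ in $R$, with the same sign at every prime. So $h$ induces an isomorphism $G'/m\to G/m$ that preserves $w_2$, the bordism classes and the images of the torsion subgroups, and has determinant $\pm1$ on the quotients. As $m$ varies, these isomorphisms form an inverse system of non-empty finite sets. The inverse of any element of the limit is a local equivalence of determinant $\pm1$. \qed

\section{Examples and applications}\label{sec:examples}

\subsection{Examples in dimension six}
The manifold $P_t$ of the introduction is the marked manifold with $b_3=0$ whose class is the image of $[\CP^3]$ under multiplication by $t$ on $H_2$. In particular $P_1=\CP^3$. For positive integers $a,b$, put $Q_{a,b}=P_a\#P_b$.

The group $H^2(Q_{a,b})$ has a basis $\xi,\eta$ with $\xi\eta=0$, such that $\xi^2$ and $\eta^2$ are $a^3$ and $b^3$ times a basis of $H^4$. Two non-zero classes in $H^2$ have product zero only if they lie on the two coordinate axes. So the product $H^2\times H^2\to H^4$ determines the unordered pair $\{a,b\}$.

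Suppose that $ab=a'b'$ is squarefree. At each prime $p$, at least one of the matrices
\[
\begin{pmatrix}a'/a&0\\0&b'/b\end{pmatrix},\qquad\begin{pmatrix}0&a'/b\\ b'/a&0\end{pmatrix}
\]
lies in $GL_2(\ZZ_p)$. As maps on $H_2$, both carry the cubic form and $p_1$ of $Q_{a,b}$ to those of $Q_{a',b'}$. By Lemma~\ref{lem:free}, the two manifolds are locally equivalent. There are no other choices at $p$, because an equivalence must preserve the pair of axes, and $p_1$ then fixes the scalars. The two matrices have determinants $1$ and $-1$.

\begin{example}
For $Q_{1,6}$ and $Q_{2,3}$, one must use the second matrix at $p=2$ and the first at $p=3$. So no local equivalence has determinant $\pm1$, and Theorem~\ref{thm:B} provides a TFT that distinguishes them. Their connected sums with $S^3\times S^3$ are indistinguishable.

A semisimple theory over an algebraically closed field is a sum of theories that are multiplicative under connected sum, up to a non-zero constant, and non-zero on $S^3\times S^3$ \cite[\S5]{RSP}. Hence no such theory distinguishes $Q_{1,6}$ from $Q_{2,3}$.
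\end{example}

\begin{example}
Novey's six-dimensional pair~\cite{Nov} consists of smoothings of $M_L\times S^2$. Here $M_L$ is the simply connected topological $4$-manifold with form $L$, and $L$ is one of the two even unimodular positive definite lattices of rank $16$. These lattices are isometric over every $\ZZ_p$. Composing with a root reflection where necessary, we may take all the isometries to have determinant $1$. They preserve the cubic form of the product, and also $p_1$, which is determined by the signature. So Theorem~\ref{thm:B} shows that no TFT at all distinguishes this pair.
\end{example}

\subsection{Higher dimensions}
For a closed connected $e$-manifold $M$, let $M^\circ$ be the complement of an open disk. For $d>e$, define
\[
\sigma_dM=\partial(M^\circ\times D^{d-e+1})=(M^\circ\times S^{d-e})\cup(S^{e-1}\times D^{d-e+1}).
\]
The projection $\sigma_dM\to M^\circ$ has a section. By Lefschetz duality,
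\begin{equation}\label{eq:spin}
H^i(\sigma_dM)\cong H^i(M^\circ)\oplus H_{d-i}(M^\circ),
\end{equation}
and the first summands form a subring.

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Let $c$ be a product of $j\geq1$ distinct primes. Consider the $2^{j-1}$ manifolds $Q_{a,b}\#(S^3\times S^3)$, indexed by the unordered factorizations $c=ab$. They are pairwise not homotopy equivalent. By Theorem~\ref{thm:upper}, all invariants of finite rank agree on them. This proves the case $d=6$.

For $d\geq7$, apply $\sigma_d$. The resulting manifolds are simply connected. By~\eqref{eq:spin}, the group $H^2$ is unchanged, and its products lie in a direct summand of $H^4$ on which they are also unchanged. So the homotopy type still determines $\{a,b\}$.

Let $Z$ be a $d$-dimensional TFT. Given $M=W\cup_YW'$, remove the disk from $W'$. Then $\sigma_dM$ is cut along $Y\times S^{d-6}$ into a piece depending only on $W$ and a piece depending only on $W'$. So $M\mapsto Z(\sigma_dM)$ is an invariant of $6$-manifolds of finite rank, and it is constant on our family.
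\end{proof}

\subsection{Non-computable field theories}
In this subsection all cohomology has coefficients in $\FF_2$. We construct cohomology rings that cannot be split into two large pieces along a small hypersurface.

\begin{lemma}\label{lem:rings}
For $d\geq3$ and $r\geq18$ there is a closed connected $d$-manifold $M_r$ whose cohomology ring $H^*$ has the following properties.
\begin{enumerate}
\item $\dim H^1=3r$, and squaring is injective on $H^1$.
\item There are no subspaces $U,U'\subseteq H^1$ of dimensions $10$ and $r$ with $U\cap U'=0$ and $UU'=0$.
\item The subspace $L=H^1\oplus\{x^2:x\in H^1\}$ satisfies $L^\perp\subseteq H^0\oplus L\oplus H^d$ for the Poincar\'e pairing.
\end{enumerate}
A triangulation of $M_r$ can be computed from $r$.
\end{lemma}

\begin{proof}
First let $d=3$. By a theorem of Postnikov~\cite{Pos}, every symmetric trilinear form $\mu$ over $\FF_2$ with $\mu(x,x,y)=\mu(x,y,y)$ is the cup product form of a closed oriented $3$-manifold. On $\FF_2^{3r}$ take
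\[
\mu(x,y,z)=\sum_ix_iy_iz_i+\omega(x,y,z),
\]
where $\omega$ is a uniformly random alternating form. Property (1) holds because $\mu(x,x,y)=\sum x_iy_i$. Then $L=H^1\oplus H^2$, which gives (3).

For fixed $U,U'$ of the stated dimensions with $U\cap U'=0$, the equation $UU'=0$ imposes at least $10\binom r2$ independent affine conditions on $\omega$. There are at most $2^{3r(r+10)}$ such pairs. Since $5r(r-1)>3r(r+10)$ for $r\geq18$, some $\omega$ satisfies (2). A suitable $3$-manifold $M$ can thus be found by searching through triangulations.

For $d\geq4$, take $\sigma_dM$. Properties (1) and (2) follow from~\eqref{eq:spin}. The subspace $L$ is the reduced cohomology of $M^\circ$. It is isotropic of dimension $6r$, and $\dim H^*=12r+2$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Put $f(P)=c_r$ if $H^*(P)\cong H^*(M_r)$ as graded rings, and $f(P)=0$ if there is no such $r$. A primitive integral class of degree one reduces to a non-zero class with square zero. So by Lemma~\ref{lem:rings}(1), $f$ vanishes when $b_1>0$. We show that $f$ has finite rank.

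Fix $Y$ and put $c=\dim H^*(Y)$. Suppose that $P=W\cup_YW'$ has the cohomology ring of $M_r$. Let $I$ and $I'$ be the kernels of restriction to $W'$ and to $W$, respectively. They are graded ideals with
\[
II'=0,\qquad\dim(I\cap I')\leq c,\qquad\operatorname{codim}(I+I')\leq c.
\]
Suppose that $u=\dim(I\cap H^1)$ is at most $u'=\dim(I'\cap H^1)$. The other case is symmetric.

We claim that $u\leq3c+10$. This is clear if $r\leq c$. If $r>c$, then $u'\geq(3r-c)/2\geq r$. If also $u\geq c+10$, then $I\cap H^1$ contains a $10$-dimensional subspace meeting $I'$ trivially, which contradicts (2). This proves the claim.

Now $I'\cap H^1$ has codimension at most $u+c$ in $H^1$. Since $I'$ is an ideal and squaring is linear, $L'=L\cap I'$ has codimension at most $e=2(u+c)$ in $L$. We have $I\subseteq L'^\perp$, so $I\cap L^\perp$ has codimension at most $e$ in $I$. By (3), $I\cap L'$ then has codimension at most $2e+2$ in $I$. But $I\cap L'\subseteq I\cap I'$, and therefore $\dim I\leq2e+2+c$.

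The image of $H^*(P)$ in $H^*(W)$ has dimension at most $\dim I+c$ and codimension at most $c$. So $\dim H^*(W)$ is bounded by a constant $\beta$ that depends only on $c$.

Call a filling or cofilling \emph{small} if its cohomology has dimension at most $\beta$. We have shown that $f(W\cup W')=0$ unless $W$ or $W'$ is small. By Lemma~\ref{lem:ring}, the small fillings give finitely many distinct rows, and the small cofillings give finitely many distinct columns. So the matrix has finite rank, and Theorem~\ref{thm:realize} applies.

For the last assertion of the theorem, take $k=\FF_2$ and let $(c_r)$ range over all sequences.
\end{proof}

\end{document}
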